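# A T(1) theorem for Sobolev spaces of every order, with applications to form boundedness and Fock–Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient testing conditions for a differential operator of any order with distributional coefficients, or a singular integral operator with smooth kernel, to map $H^s(\mathbb R^n)$ into $H^{-t}(\mathbb R^n)$, for all real $s,t$. This extends the Maz'ya–Verbitsky form boundedness theorem from order two to every order. We also characterize the pointwise multipliers from $H^{s,p}$ to $H^{-t,p}$ for all real $s,t$ and $1<p<\infty$. As an application we answer a question of Cao, He, Li and Shen on Hermite–Sobolev multipliers, and determine when Zhu's operator $S_\varphi$ is bounded between any two Fock–Sobolev spaces. The main new tool is a triangular truncation theorem on trees.

## 1. Introduction

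Write $\Lambda=(1-\Delta)^{1/2}$, $H^{s,p}=\Lambda^{-s}L^p(\mathbb R^n)$, $H^s=H^{s,2}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Throughout, $1<p<\infty$ and the pairing $\langle\cdot,\cdot\rangle$ is bilinear.

### Previous results

Following [CLSWY, WW], Cao, He, Li and Shen [CHLS] studied Zhu's operator
$$S_\varphi F(z)=\pi^{-n}\int_{\mathbb C^n}F(w)e^{z\cdot\bar w}\varphi(z-\bar w)e^{-|w|^2}dw .$$
They showed that it is bounded on the Fock–Sobolev space $F^{s,2}$, $s\ge0$, exactly when a function determined by $\varphi$ multiplies the Hermite–Sobolev space of order $s$. They asked for a characterization of these multipliers. Thangavelu [Th] raised the question again and gave a partial answer for integer $s$.

This is a case of a general question: when is an operator with rough coefficients bounded from $H^{s,p}$ to $H^{-t,p}$? The best results known to me are the following.

* **Multipliers.** Maz'ya and Shaposhnikova [MS] treated spaces whose orders have the same sign. For $s,t>0$ and $p=2$, Maz'ya and Verbitsky solved $s=t=1$ and $s=t=\frac12$ [MV1, MV2], Cascante and Ortega solved $0<s=t<1$ [CO], and Lemarié-Rieusset and Gala treated $t<s<n/2$ [LG]. For general $p$, Belyaev and Shkalikov [BS] solved the range $s\ge t$, $s>n/p$, and its dual.
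* **Differential operators.** Maz'ya and Verbitsky [MV3] characterized the second order operators bounded from $H^1$ to $H^{-1}$. They named higher order operators and $L^p$ inequalities as natural extensions.
* **Singular integrals.** The case $s=t=0$ is the David–Journé theorem [DJ]. Criteria for spaces of small positive order, and for maps from $L^2$ to $\dot H^s$, are in [Me, MM, Y]. Di Plinio, Green and Wick [DGW] gave nearly sharp conditions at higher order.

### New results

Fix $s,t\in\mathbb R$ and put $m=s+t$. Let $T:C_c^\infty\to\mathcal D'$ be continuous and linear, with transpose $T^\top$. Assume that its kernel is smooth off the diagonal and that, for all $\alpha,\beta,b$,
$$|\partial_x^\alpha\partial_y^\beta K(x,y)|\le C_{\alpha\beta b}\,|x-y|^{-n-m-|\alpha|-|\beta|}\langle x-y\rangle^{-b}.\tag{K}$$
Every differential operator with distributional coefficients satisfies (K), since its kernel vanishes off the diagonal.

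A *bump* on a ball $B$ of radius $r\le1$ is a function $\phi\in C_c^\infty(B)$ with $|\partial^\gamma\phi|\le r^{-|\gamma|}$ for $|\gamma|\le N_0$. The *weak boundedness property* says that, for some $N_0$,
$$|\langle T\phi,\phi'\rangle|\le Cr^{n-m}\quad\text{for all bumps }\phi,\phi'\text{ on the same ball.}\tag{W}$$

Under (K) and (W), $T$ maps polynomials to tempered distributions (§3). So there are unique distributions $F_\alpha,G_\beta$ with
$$\Lambda^{-t}TP=\sum_{|\alpha|\le s}F_\alpha\partial^\alpha P\quad(\deg P\le s),\qquad \Lambda^{-s}T^\top P=\sum_{|\beta|\le t}G_\beta\partial^\beta P\quad(\deg P\le t).$$
For example, $F_0=\Lambda^{-t}T1$. Put
$$D_F=\sum_{|\alpha|<s}F_\alpha\partial^\alpha,\qquad D_G=\sum_{|\beta|<t}G_\beta\partial^\beta .$$
Below, $D^*$ is the formal Hermitian adjoint, $\mathrm{bmo}$ is local BMO, and conditions over empty index sets are void.

**Theorem 1.** *An operator $T$ satisfying (K) is bounded from $H^s$ to $H^{-t}$ if and only if:*

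1. *(W) holds;*
2. *$F_\alpha\in\mathrm{bmo}$ for $|\alpha|=s$, and $G_\beta\in\mathrm{bmo}$ for $|\beta|=t$;*
3. *the coefficients of $D_F,D_G$ are in $L^2_{\rm loc}$ and, for all cubes $Q$ of side at most $1$,*
$$\|D_F^*(1_QD_FP)\|_{H^{-s}}\le C\|D_FP\|_{L^2(Q)}\qquad(\deg P<s),$$
$$\|D_G^*(1_QD_GP)\|_{H^{-t}}\le C\|D_GP\|_{L^2(Q)}\qquad(\deg P<t).$$

On each cube, condition 3 compares two quadratic forms on a space of fixed finite dimension. For $0<s\le1$ it is the Kerman–Sawyer condition [KS] for the measure $|F_0|^2dx$. For $s=t$, the theorem describes all differential operators that are form bounded relative to $(1-\Delta)^s$. It applies to systems entry by entry.

**Theorem 2.** *An operator $T$ satisfying (K) is bounded from $H^{s,p}$ to $H^{-t,p}$ if and only if conditions 1 and 2 hold and both $D_F:H^{s,p}\to L^p$ and $D_G:H^{t,p'}\to L^{p'}$ are bounded.*

For $\sigma>0$, let $X^{\sigma,p}$ consist of those $\Gamma\in L^p_{\rm loc}$ with
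$$\int_E|\Gamma|^p\le C\operatorname{Cap}_{\sigma,p}(E)\quad\text{for all compact }E,$$
where $\operatorname{Cap}_{\sigma,p}$ is Bessel capacity. This is equivalent to $\|\Gamma u\|_p\lesssim\|u\|_{H^{\sigma,p}}$ [AH, §7.2]. Theorem 2 is therefore explicit for all $p$ when $s,t\le1$, and it contains the $L^p$ version of [MV3]. For general $T$ with $p\ne2$ and $\max(s,t)>1$, it reduces the problem to two trace inequalities, for which I do not give a test on cubes. For multipliers the answer is explicit in all cases.

**Theorem 3.** *Let $s+t\ge0$. A distribution $V$ multiplies $H^{s,p}$ into $H^{-t,p}$ if and only if it is tempered and*

* *$\Lambda^{-t}V\in X^{s,p}$, if $s>0$;*
* *$\Lambda^{-s}V\in X^{t,p'}$, if $t>0$;*
* *$V\in L^\infty$, if $s+t=0$.*

*If $s+t<0$, the only multiplier is zero.*

For real $\sigma$, let $W^\sigma=(-\Delta+|x|^2)^{-\sigma/2}L^2$ be the Hermite–Sobolev space. Let $F^{\sigma,2}$ consist of the entire functions $\sum c_\alpha z^\alpha/\sqrt{\alpha!}$ with $\sum(2|\alpha|+n)^\sigma|c_\alpha|^2<\infty$. Fix $\chi\in C_c^\infty$ equal to $1$ on the unit ball, and put
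$$\rho_a=(1+|a|)^{-1},\qquad V_a(y)=\rho_a^{s+t}\chi(y)V(a+\rho_ay)\qquad(a\in\mathbb R^n).$$

**Theorem 4.** *Let $s,t\in\mathbb R$.*

*(a) A distribution $V$ multiplies $W^s$ into $W^{-t}$ if and only if the $V_a$ satisfy the conditions of Theorem 3, with $p=2$, uniformly in $a$.*

*(b) Let $\varphi\in\bigcup_\sigma F^{\sigma,2}$. Then $S_\varphi$, defined on polynomials, is bounded from $F^{s,2}$ to $F^{-t,2}$ if and only if the condition in (a) holds for the distribution*
$$V(x)=(2\pi)^{-n/2}e^{2|x|^2}\int_{\mathbb R^n}\varphi(\xi)e^{-|\xi|^2/2-2ix\cdot\xi}\,d\xi .$$

Taking $t=-s<0$ answers the question of [CHLS]: $V$ multiplies $W^s$ if and only if
$$V\in L^\infty\quad\text{and}\quad\sup_{a,E}\ \frac{1}{\operatorname{Cap}_{s,2}(E)}\int_E|\Lambda^sV_a|^2<\infty .$$

All proofs are quantitative, so uniform hypotheses give uniform conclusions.

### Differential operators

The coefficients of $L=\sum a_\gamma\partial^\gamma$ satisfy, for every $x_0$,
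$$\gamma!\,a_\gamma=\sum_{\beta\le\gamma}\binom\gamma\beta(x_0-x)^{\gamma-\beta}L\big((x-x_0)^\beta\big).\tag{1}$$
Hence (W) for $L$ is equivalent to $|\langle a_\gamma,\phi\rangle|\lesssim r^{n-m+|\gamma|}$ for all bumps $\phi$. This means that $a_\gamma\in B^{|\gamma|-m}_{\infty,\infty}$ for $|\gamma|<m$, that $a_\gamma\in L^\infty$ for $|\gamma|=m$, and that $a_\gamma=0$ for $|\gamma|>m$. Writing $\mathrm{Op}$ for Fourier multipliers, Leibniz's formula gives
$$F_\alpha=\sum_{\gamma+\delta=\alpha}\frac{(-i)^{|\delta|}}{\delta!}\mathrm{Op}\big(\partial_\xi^\delta\langle\xi\rangle^{-t}\big)a_\gamma .\tag{2}$$
So all the conditions are expressed directly in the coefficients. In §8 we show that the simpler requirement $F_\alpha\in X^{s-|\alpha|,2}$, suggested by the second order theory, is not necessary.

### Method

As in the classical T(1) theory [DJ, Me, DGW], $T$ is a bounded operator plus two paraproducts. The difficulty is to show that the paraproducts cannot cancel each other. Maz'ya and Verbitsky prove necessity at order two using powers of equilibrium potentials and gauge transformations. We use the general truncation theorem of §2.

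## 2. Triangular truncation on trees

Points $z_1,z_2,\dots\in\mathbb C^d$ are revealed one at a time, and $z_0=0$. We have $d$ *clocks*. After seeing $z_j$ we may ring some of them. A clock that rings at time $j$ *records* $z_j-z_i$, where $i$ is its previous ringing time, or $0$ if there is none.

**Lemma 5.** *There is $C=C(d)$ with the following property. For each $\varepsilon>0$ there is a ringing rule, using only the points revealed so far, such that for every $j$ and every linear functional $L$,*
$$|L(z_j)|\le C\max\Big(\varepsilon|L|,\ \max_{\delta\text{ recorded by time }j}|L(\delta)|\Big).$$

*Proof.* Choose an integer $k$ with $(1+16^{-d})^k>22^{2d}$. Put $C_d=2$ and $C_e=10C_{e+1}+10k+4$ for $0\le e<d$.

Divide step $j$ into $d+1$ *moments*: first read $z_j$, then examine clocks $d,d-1,\dots,1$ in this order. At a moment $a$, let $z(a)$ be the current point. Let $q_a(L)$ be the maximum of $\varepsilon|L|$ and of $|L(\delta)|$ over all $\delta$ recorded up to and including $a$. The $q_a$ are nondecreasing norms.

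When clock $e$ is examined, it rings if its pending increment $\delta$ satisfies $|L(\delta)|>C_eq(L)$ for some $L$, where $q$ is the norm at the preceding moment. At the initial moment all clocks count as examined and rung.

Call a pair of moments $a\le b$, with $w=z(b)-z(a)$, *$e$-bad* if:

* (i) at both moments, clocks $e+1,\dots,d$ have been examined since the last reading;
* (ii) there is an $e$-dimensional space $E$ of functionals on which $q_b\le2q_a$ and $|L(w)|\le2q_a(L)$;
* (iii) $|L(w)|>C_eq_b(L)$ for some functional $L$.

Failure of the lemma with $C=C_0$ gives a $0$-bad pair. There is no $d$-bad pair, since then (ii) contradicts (iii). It suffices to produce an $(e+1)$-bad pair from an $e$-bad pair with $e<d$.

Take $L$ as in (iii) with $q_b(L)=1$. Then $L\notin E$. Let $L_0$ minimize $q_a$ on $L+E$. Since $q_a(L-L_0)\le2$, (ii) gives $|L_0(w)|>C_e-4$. For $a\le c\le b$ and $L'\in L+E$,
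$$q_c(L_0)\le q_c(L')+2q_a(L_0-L')\le5q_c(L').\tag{3}$$
In particular $q_b(L_0)\le5$.

Let $t_1<\dots<t_\nu$ be the moments in $(a,b]$ at which clock $e+1$ rings. Then $w$ is the sum of the increments recorded at these moments, plus the increment pending at $b$, minus the one pending at $a$. By (i), $|L_0|$ is at most $5C_{e+1}$ on each pending increment. Hence
$$\sum_iq_{t_i}(L_0)>C_e-4-10C_{e+1}=10k .$$
Each term is at most $5$. So some $i\le\nu-k$ satisfies $q_{t_{i+k}}(L_0)\le2q_{t_i}(L_0)$; otherwise each residue class modulo $k$ would sum to at most $10$.

Put $E'=E\oplus\mathbb CL_0$. For $H=H_0+\zeta L_0$ with $H_0\in E$, (3) gives $q_{t_i}(\zeta L_0)\le5q_{t_i}(H)$, and therefore $q_{t_i}(H_0)\le6q_{t_i}(H)$. Consequently
$$q_{t_{i+k}}\le22\,q_{t_i}\quad\text{on }E'.$$

Now let $q\le q'$ be norms on $E'$, with unit balls $B\supset B'$. If $q'(H)>2$ for some $H\in B$, then $B$ contains the disjoint sets $B'$ and $\frac34H+\frac14B'$. Thus $\operatorname{vol}B\ge(1+16^{-d})\operatorname{vol}B'$. By the choice of $k$, there is $l\in(i,i+k]$ with $q_{t_l}\le2q_{t_{l-1}}$ on $E'$.

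Let $a'=t_{l-1}$, and let $b'$ be the moment just before $t_l$. This pair is $(e+1)$-bad. Property (i) follows from the order of examination. Property (ii) holds on $E'$ because $z(b')-z(a')$ is recorded at $t_l$. Property (iii) is the ringing condition at $t_l$. ∎

Consider a finite forest, with vertices written as cubes and ancestry as inclusion. Attach the indices $\mu$ and $\lambda$ of two finite sets to vertices $\mu^*$ and $\lambda^*$. Give the sequences $f=(f_\mu)$ and $g=(g_\lambda)$ any norms that are monotone in the moduli of the entries. Identify a matrix $\Pi$ with the bilinear form $\sum\Pi_{\lambda\mu}f_\mu g_\lambda$.

**Proposition 6.** *Suppose that $\Pi'_{\lambda\mu}=0$ unless $\mu^*\subsetneq\lambda^*$, and that $\Pi_{\lambda\mu}=0$ unless $\lambda^*\subseteq\mu^*$. Suppose that for $\lambda^*\subseteq\mu^*$,*
$$\Pi_{\lambda\mu}=b_\lambda R_{Q_k}\cdots R_{Q_1}\xi_\mu ,$$
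*where $\mu^*=Q_0\supset Q_1\supset\dots\supset Q_k=\lambda^*$ is the connecting chain, $\xi_\mu\in\mathbb C^d$, the $R_Q$ are $d\times d$ matrices, and the $b_\lambda$ are linear functionals. Then*
$$\|\Pi\|\le d\,C(d)\,\|\Pi+\Pi'\| .$$

*Proof.* By continuity we may assume that all $R_Q$ are invertible. Transporting vectors and functionals to the roots, we can write $\Pi_{\lambda\mu}=L_\lambda(x_\mu)$ for $\lambda^*\subseteq\mu^*$. Put $z_Q=\sum_{\mu^*\supseteq Q}f_\mu x_\mu$. Then
$$\Pi(f,g)=\sum_\lambda g_\lambda L_\lambda(z_{\lambda^*}).$$

Run the rule of Lemma 5 on the points $z_Q$ down each branch. Whether a clock rings at $Q$ depends only on $Q$ and its ancestors. Let $f^{e,k}$ be the restriction of $f$ to those $\mu$ for which clock $e$ rings at exactly $k-1$ strict ancestors of $\mu^*$.

For each $\lambda$, choose an increment $\delta_\lambda$ that maximizes $|L_\lambda(\delta)|$ among those recorded at or above $\lambda^*$. If it is the $k$th record of clock $e$, give $\lambda$ the label $(e,k)$. If there are no such records, leave $\lambda$ unlabelled. Let $g^{e,k}$ be the restriction of $g$ to the label $(e,k)$, with phases changed so that $g^{e,k}_\lambda L_\lambda(\delta_\lambda)\ge0$.

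If $\lambda$ has label $(e,k)$, then $\sum_{\mu^*\supseteq\lambda^*}f^{e,k}_\mu x_\mu=\delta_\lambda$. Also $f^{e,k}_\mu=0$ whenever $\mu^*\subsetneq\lambda^*$, so $\Pi'(f^{e,k},g^{e,k})=0$. Lemma 5 gives
$$|\Pi(f,g)|\le C\varepsilon\sum_\lambda|g_\lambda||L_\lambda|+C\sum_{e=1}^d\sum_k(\Pi+\Pi')(f^{e,k},g^{e,k}).$$
With independent random signs $\epsilon_k$, the inner sum equals
$$\mathbb E\,(\Pi+\Pi')\Big(\sum_k\epsilon_kf^{e,k},\sum_k\epsilon_kg^{e,k}\Big).$$
For fixed $e$, the $f^{e,k}$ have disjoint supports, and so do the $g^{e,k}$. So this is at most $\|\Pi+\Pi'\|\,\|f\|\,\|g\|$. Let $\varepsilon\to0$. ∎

## 3. Reduction to paraproducts

### Necessity of (W)

Put $\sigma_0=\lceil|s|+|t|\rceil$. We may always increase $N_0$, so assume $N_0>\sigma_0$. Suppose that $T$ is bounded, and let $\phi,\phi'$ be bumps on $B(x_0,r)$.

Choose bounded multiples of bumps $\phi_1$ on $B(x_0+3re_1,r)$ and $\phi_1'$ on $B(x_0-3re_1,r)$, with the same moments up to order $\sigma_0$ as $\phi$ and $\phi'$ respectively. Then $\|\phi-\phi_1\|_{H^{\sigma,p}}\lesssim r^{n/p-\sigma}$ for $|\sigma|\le\sigma_0$. This is immediate for $\sigma=\sigma_0$, follows from Poincaré's inequality for $\sigma=-\sigma_0$, and follows by interpolation in between. The analogous bound holds for $\phi'-\phi_1'$. Thus
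$$|\langle T(\phi-\phi_1),\phi'-\phi_1'\rangle|\lesssim r^{n-m}.$$
The three terms involving $\phi_1$ or $\phi_1'$ have separated supports, so they are $O(r^{n-m})$ by (K). This proves (W).

For the rest of §§3–4 we assume (K) and (W).

### A basic estimate

Put $k_0=2\sigma_0+1$ and $a=k_0+n+2$, and fix an integer $M>N_0+n+a+\sigma_0$. Given $x_0$ and $0<r\le1$, write $\tilde u(x)=u(x_0+rx)$ and
$$[\tilde u]=\sup_{x,\ |\gamma|\le N_0}\langle x\rangle^{-a}|\partial^\gamma\tilde u(x)|.$$
Call $\theta$ a *molecule at $(x_0,r)$* if $\tilde\theta=\partial_i^M\Theta$ for some $i$, where $|\partial^\gamma\Theta|\lesssim\langle x\rangle^{-M}$ for $|\gamma|\le2M$. When $r=1$ we also allow $\tilde\theta=\Theta$.

**Lemma 7.** *For such a molecule, $|\langle Tu,\theta\rangle|\lesssim r^{n-m}[\tilde u]$.*

*Proof.* Rescale by $r$ and divide the form by $r^{n-m}$. Decompose $\tilde u$ and $\tilde\theta$ by a smooth lattice partition of unity whose supports have diameter less than $\frac14$. By (W), the pairs of pieces at distance at most $\frac14$ contribute $\lesssim[\tilde u]\int\langle x\rangle^{a-M}dx$.

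The other pairs sum to an integral against a smooth kernel $K_1$, and (K) gives $|\partial_{x_i}^MK_1|\lesssim\langle x-y\rangle^{-n-m-M}$. After integration by parts, they contribute at most a constant times
$$[\tilde u]\iint\langle x-y\rangle^{-n-m-M}\langle x\rangle^{-M}\langle y\rangle^a\,dx\,dy\lesssim[\tilde u].$$
If $r=1$, then $K_1$ decays rapidly and no integration by parts is needed. ∎

For each fixed $r$, the kernel $K_1$ decays rapidly. So this splitting also defines $\langle Tu,\theta\rangle$, as a limit over cutoffs and mollifications, for $C^{N_0}$ functions with $u$ of polynomial growth and $\theta$ of sufficiently fast decay. In particular, $TP$ is tempered for every polynomial $P$.

### Wavelets

Take a real tensor product Daubechies basis $(\psi_\lambda)$ whose smoothness and number of vanishing moments are large compared with $M$. Each $\lambda$ has a generation $j_\lambda\ge0$ and a dyadic cube $Q_\lambda$, with side $\ell_\lambda=2^{-j_\lambda}$ and centre $x_\lambda$. Generation $0$ includes the scaling functions. We normalize so that the $|Q_\lambda|^{-1/2}\psi_\lambda$ are orthonormal. We use the following standard facts [Me, FJ].

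* For $|\sigma|\le N_0+n$,
$$\Big\|\sum f_\lambda\ell_\lambda^\sigma\psi_\lambda\Big\|_{H^{\sigma,p}}\approx\|f\|_p:=\Big\|\Big(\sum|f_\lambda|^21_{Q_\lambda}\Big)^{1/2}\Big\|_{L^p}.$$
* Let $E_j$ be the projection onto generations $\le j$, with $E_{-1}=0$. Its range is spanned by lattice translates of one compactly supported function at scale $2^{-j-1}$. Its kernel is supported in $|x-y|\lesssim2^{-j}$, and it reproduces polynomials of degree $\le M$. For $u\in C_c^\infty$, $E_ju\to u$ in $C^M$ with supports in a fixed compact set.
* Call $(b_\lambda)$ *Carleson* if $\sum_{Q_\lambda\subseteq Q}|b_\lambda|^2|Q_\lambda|\lesssim|Q|$ for all dyadic $Q$. An example is $b_\lambda=|Q_\lambda|^{-1}\langle F,\psi_\lambda\rangle$ with $F\in\mathrm{bmo}$. For such sequences, $H^1$–BMO duality gives
$$\sum|b_\lambda w_\lambda g_\lambda||Q_\lambda|\lesssim\big\|\sup_\lambda|w_\lambda|1_{Q_\lambda}\big\|_{L^p}\|g\|_{p'}.\tag{4}$$

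For $|\tau|\le\sigma_0$, the function $\ell_\lambda^{-\tau}\Lambda^{-\tau}\psi_\lambda$ is a molecule at $(x_\lambda,\ell_\lambda)$. Indeed, for a wavelet $\psi$ with vanishing moments in $x_i$, take
$$\widehat\Theta=(\ell_\lambda^2+|\xi|^2)^{-\tau/2}(i\xi_i)^{-M}\widehat\psi .$$
The moments and smoothness of $\psi$ make the derivatives of $\xi^\gamma\widehat\Theta$ up to order $M$ uniformly bounded in $L^1$, for $|\gamma|\le2M$. Scaling functions are covered by the case $r=1$.

We also need a version of the one-third trick. Choose $c$ so that $Q_\lambda\cup\operatorname{supp}\psi_\lambda$ lies in a closed cube $I_\lambda$ of side $c\ell_\lambda$, and fix an integer $h_0$ with $2^{h_0}>3c$. For $\omega\in\{0,1,2\}^n$, let $\mathcal G_\omega$ be the dyadic cubes of side at most $2^{h_0}$, translated by $2^{h_0}\omega/3$.

In each coordinate, the endpoints of the three grids at side $L$ partition $(L/3)\mathbb Z$. For $L=2^{h_0}\ell_\lambda$, a side of $I_\lambda$ contains at most one of these points. So $\lambda$ has a *colour* in $\{0,1,2\}^n$ with this property: if $\omega$ differs from the colour in every coordinate, then $I_\lambda$ lies in the interior of a cube $\lambda^*\in\mathcal G_\omega$ of side $2^{h_0}\ell_\lambda$. Any two colours admit a common such $\omega$.

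### The matrix of $T$

For finitely supported $f,g$, put
$$u=\sum f_\mu\ell_\mu^s\psi_\mu,\qquad v=\sum g_\lambda\ell_\lambda^t\psi_\lambda,\qquad A(f,g)=\langle Tu,v\rangle .$$
A form is called *bounded* if it is $O(\|f\|_p\|g\|_{p'})$. By the facts above, $T$ is bounded if and only if $A$ is. Let $A^{(h)}$ be the part of $A$ with $j_\lambda-j_\mu=h$. Put $A^+=\sum_{h\ge0}A^{(h)}$ and $A^-=A-A^+$. Let $J^k_\lambda$ take the Taylor polynomial of degree $k$ at $x_\lambda$, with $J_\lambda^{-1}=0$.

**Lemma 8.** *Let $-1\le k\le k_0$ and $h\ge0$, and let $\theta_\lambda$ be molecules at $(x_\lambda,\ell_\lambda)$. The matrix with entries*
$$\ell_\mu^s\ell_\lambda^t\langle T(\psi_\mu-J^k_\lambda\psi_\mu),\theta_\lambda\rangle\qquad(j_\lambda-j_\mu=h)$$
*has norm $\lesssim2^{-h(k+1-s)}$.*

*Proof.* Put $U=\psi_\mu-J^k_\lambda\psi_\mu$ and $y=(x_\lambda-x_\mu)/\ell_\mu$, and rescale at $(x_\lambda,\ell_\lambda)$. If $|y|$ is bounded, Taylor's formula gives $[\tilde U]\lesssim2^{-h(k+1)}$. If $|y|$ is large, the Taylor polynomial vanishes and $\tilde U$ is supported in $|x|\gtrsim2^h|y|$, so $[\tilde U]\lesssim(2^h|y|)^{-a}$. By Lemma 7, the entries are
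$$\lesssim2^{-h(k+1-s)}|Q_\lambda|\langle y\rangle^{-n-1}.$$
Let $f_{[j]}=\sum_{j_\mu=j}|f_\mu|1_{Q_\mu}$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator. The form is at most a constant times $2^{-h(k+1-s)}\sum_j\int(\mathcal Mf_{[j]})\,g_{[j+h]}$. Apply the Fefferman–Stein inequality. ∎

Taking $k=-1$, for both $T$ and $T^\top$, gives
$$\|A^{(h)}\|\lesssim2^{\sigma_0|h|}\qquad(h\in\mathbb Z).\tag{5}$$

Now put $J_\lambda=J_\lambda^k$ with $k=\max(\lfloor s\rfloor,-1)$, so that $k+1>s$. By Lemma 8, $A^+$ differs by a bounded form from the paraproduct
$$\Pi(f,g)=\sum_\lambda g_\lambda\ell_\lambda^t\langle TJ_\lambda E_{j_\lambda}u,\psi_\lambda\rangle .$$
Likewise, $A^-$ differs by a bounded form from
$$\Pi'(f,g)=\sum_\mu f_\mu\ell_\mu^s\langle T^\top J'_\mu E_{j_\mu-1}v,\psi_\mu\rangle ,$$
where $J'_\mu$ has degree $\max(\lfloor t\rfloor,-1)$.

## 4. Proof of Theorem 2

**Proposition 9.** *If $A$ is bounded, then so are $A^+$ and $A^-$.*

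*Proof.* The form $\Pi+\Pi'$ is bounded, and we must bound $\Pi$. Restrict $\mu$ to a finite set of one colour, and $\lambda$ to a finite set of one colour. Attach cubes $\mu^*,\lambda^*$ from a common grid. These cubes and their ancestors form a finite forest.

If $\Pi_{\lambda\mu}\ne0$, then $j_\lambda\ge j_\mu$ and $x_\lambda\in\operatorname{supp}\psi_\mu$, so $\lambda^*\subseteq\mu^*$. Similarly, $\Pi'_{\lambda\mu}\ne0$ implies $\mu^*\subsetneq\lambda^*$.

For a grid cube $Q$ of side $2^{h_0-j}$, let $Z_Q$ be the space of restrictions to $Q$ of functions in the range of $E_j$. Its dimension is bounded by a fixed $d$. Restriction maps $Z_Q$ into $Z_{Q'}$ for each child $Q'$. For $\lambda^*\subseteq\mu^*$, the entry $\Pi_{\lambda\mu}$ is obtained by restricting $\ell_\mu^s\psi_\mu\in Z_{\mu^*}$ down the chain to $\lambda^*$, and then applying the functional $U\mapsto\ell_\lambda^t\langle TJ_\lambda U,\psi_\lambda\rangle$.

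Embed each $Z_Q$ in $\mathbb C^d$ and extend these maps linearly. Proposition 6 gives a bound independent of the finite sets. Sum over the $9^n$ pairs of colours. ∎

**Proposition 10.** *The form $A^+$ is bounded if and only if $F_\alpha\in\mathrm{bmo}$ for $|\alpha|=s$ and $D_F:H^{s,p}\to L^p$ is bounded.*

Theorem 2 follows from the necessity of (W), Proposition 9, and Proposition 10 applied to $T$ and to $T^\top$. The part $A^{(0)}$, which is counted twice, is bounded by (5).

*Proof.* If $s<0$, then $\Pi=0$ and there is nothing to prove. Assume $s\ge0$.

**Step 1: moving $\Lambda^{-t}$ onto the operator.** Define $\Omega$ by
$$\Lambda^{-t}\sum g_\lambda\psi_\lambda=\sum(\Omega g)_\nu\,\ell_\nu^t\psi_\nu .$$
It is an isomorphism for the norm $\|\cdot\|_{p'}$. Let $\Omega^{(h)}$ be its part that raises the generation by $h$.

In each entry $\langle\Lambda^{-t}\psi_\lambda,\psi_\nu\rangle$, put $\Lambda^{-t}$ on the finer wavelet. If $h\ne0$, the resulting molecule annihilates polynomials of degree $\le k_0$. Lemma 8 for the identity operator, with both orders zero and $k=k_0$, gives
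$$\|\Omega^{(h)}\|\lesssim2^{|t||h|}2^{-(k_0+1)|h|}\le2^{-(\sigma_0+1)|h|}.$$
The same argument applies to $\Omega^{-1}$.

Put $\tilde A(f,g)=\langle Tu,\Lambda^{-t}\sum g_\lambda\psi_\lambda\rangle$. Then $\tilde A(f,g)=A(f,\Omega g)$, because $Tu\in H^{-N_0-n}$ and the wavelet expansion converges in $H^{N_0+n}$. Hence
$$\tilde A^+(f,g)-A^+(f,\Omega g)=\sum_{h,h'}\big(1_{h\ge h'}-1_{h\ge0}\big)A^{(h)}(f,\Omega^{(h')}g).$$
Only terms with $|h|\le|h'|$ occur, so the right side is bounded by (5).

For finitely supported $f$, this identity extends by absolute convergence to all $g$ with $\sum_j2^{\sigma_0j}\|g1_{\{j_\lambda=j\}}\|_{p'}<\infty$. This class is preserved by $\Omega^{\pm1}$. So $A^+$ is bounded if and only if $\tilde A^+$ is.

Let $\mathbb D=\sum_{|\alpha|\le s}F_\alpha\partial^\alpha$. By Lemma 8 with $\theta_\lambda=\ell_\lambda^{-t}\Lambda^{-t}\psi_\lambda$, the form $\tilde A^+$ differs by a bounded form from
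$$\Pi_{\mathbb D}(f,g)=\sum_\lambda g_\lambda\langle\mathbb DJ_\lambda E_{j_\lambda}u,\psi_\lambda\rangle .$$
It remains to decide when $\Pi_{\mathbb D}$ is bounded.

**Step 2: local bounds.** Suppose that $\Pi_{\mathbb D}$ is bounded. We show that $F_\alpha\in\mathrm{bmo}$ for $|\alpha|=s$, and that
$$\|F_\alpha\|_{L^p(B(x_0,r))}\lesssim r^{n/p+|\alpha|-s}\qquad(|\alpha|<s,\ r\le1).\tag{6}$$

Let $r=2^{-j}$, $B=B(x_0,r)$ and $P=(x-x_0)^\beta$ with $|\beta|\le s$. On $B$, expand $\mathbb DP$ in the wavelets that meet $B$. Write the expansion as $\Phi_0+\Phi_1$, where $\Phi_1$ collects the generations $\ge j$.

Let $u$ be $P$ times a cutoff at scale $r$ that equals $1$ on a large fixed multiple of $B$. Then $J_\lambda E_{j_\lambda}u=P$ for every $\lambda$ occurring in $\Phi_1$. By duality,
$$\|\Phi_1\|_{L^p}\lesssim\|u\|_{H^{s,p}}\lesssim r^{n/p+|\beta|-s}.$$
For $\lambda$ occurring in $\Phi_0$, Lemma 7 gives $|Q_\lambda|^{-1}|\langle\mathbb DP,\psi_\lambda\rangle|\lesssim\ell_\lambda^{|\beta|-s}$. Summing over generations, we get $|\Phi_0|\lesssim r^{|\beta|-s}$ if $|\beta|<s$, and $|\nabla\Phi_0|\lesssim r^{-1}$ if $|\beta|=s$. If $r=1$, then $\Phi_0=0$. Formula (1) now gives (6) and the bmo bounds.

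Boundedness of $D_F$ also implies (6), by testing on the same $u$ and using (1). So in both directions of the proposition we may assume (6) and the bmo condition.

**Step 3: the terms of order $s$.** The difference $\Pi_{\mathbb D}-\Pi_{D_F}$ equals
$$\sum_{|\alpha|=s}\sum_\lambda g_\lambda\langle F_\alpha,\psi_\lambda\rangle\,\partial^\alpha E_{j_\lambda}u(x_\lambda).$$
This sum is empty unless $s$ is an integer. In that case polynomial reproduction and Poincaré's inequality give $|\partial^\alpha E_{j_\lambda}u(x_\lambda)|\lesssim\inf_{Q_\lambda}\mathcal M(\nabla^su)$. So the difference is bounded by (4).

**Step 4: the lower order terms.** By (6), $D_F$ satisfies (K) and (W) with orders $(s,0)$. The decomposition of §3, applied to $D_F$ with $v=\sum g_\lambda\psi_\lambda$, shows that up to a bounded form,
$$\langle D_Fu,v\rangle=\Pi_{D_F}(f,g)+\sum_\mu f_\mu b_\mu\,(E_{j_\mu-1}v)(x_\mu)\,|Q_\mu|,\qquad b_\mu=\frac{\ell_\mu^s}{|Q_\mu|}\int D_F\psi_\mu .$$
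By (6),
$$|b_\mu|\lesssim\sum_{|\alpha|<s}\ell_\mu^{s-|\alpha|}|Q_\mu|^{-1}\int_{I_\mu}|F_\alpha|\lesssim1.$$
For dyadic $Q$ of side $\ell(Q)\le1$, summing a geometric series gives
$$\sum_{Q_\mu\subseteq Q}|b_\mu|^2|Q_\mu|\lesssim\sum_{Q_\mu\subseteq Q}|b_\mu||Q_\mu|\lesssim\sum_{|\alpha|<s}\ell(Q)^{s-|\alpha|}\int_{CQ}|F_\alpha|\lesssim|Q|.$$
So $(b_\mu)$ is Carleson. Since $|E_{j_\mu-1}v(x_\mu)|\lesssim\inf_{Q_\mu}\mathcal Mv$, the sum involving $b_\mu$ is bounded by (4). Hence $\Pi_{D_F}$ is bounded if and only if $D_F$ is. ∎

## 5. Proof of Theorem 1

Theorem 1 follows from Theorem 2 and the next proposition.

**Proposition 11.** *Let $s>0$ and $D=\sum_{|\alpha|<s}F_\alpha\partial^\alpha$ with $F_\alpha\in L^2_{\rm loc}$. Then $D:H^s\to L^2$ is bounded if and only if*
$$\Big|\int_QDu\,\overline{DP}\Big|\le C\|u\|_{H^s}\|DP\|_{L^2(Q)}\tag{7}$$
*for all $u\in C_c^\infty$, all cubes $Q$ of side at most $1$, and all $P$ of degree less than $s$.*

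*Proof.* Necessity is the Cauchy–Schwarz inequality. Assume (7). Take $P$ to be a monomial centred in $Q$, and $u$ a cutoff of $P$ that equals $P$ on $Q$. With (1), this gives (6) for $p=2$.

Put $\eta_\mu=\ell_\mu^s|Q_\mu|^{-1/2}D\psi_\mu$, and let $(\cdot,\cdot)$ be the $L^2$ inner product. We must prove
$$\sum_\mu|(g,\eta_\mu)|^2\lesssim\|g\|_{L^2}^2 .$$
By (6), $\|\eta_\mu\|_{L^2}\lesssim1$. Bounded overlap then gives the estimate for each single generation. So we may restrict to a finite set of indices of one colour with $j_\mu\ge h_0$. Attach cubes $\mu^*$ from one grid. They have side at most $1$.

For a grid cube $Q$, choose a polynomial $z_Q$ such that $1_QDz_Q$ is the orthogonal projection of $g$ onto
$$Y_Q=\{1_QDP:\deg P<s\}.$$
Let $\mathbb P_i$ be the orthogonal projection onto $\bigoplus_{\ell(Q)=2^{-i}}Y_Q$. These projections increase with $i$.

Let $\ell(\mu^*)=2^{-i}$. On each grid subcube of $\mu^*$ of side $2^{-i-h}$, replace $\psi_\mu$ by its Taylor polynomial of the largest degree less than $s$. For $|\alpha|<s$, the error in $\partial^\alpha\psi_\mu$ is $O(2^{-h}\ell_\mu^{-|\alpha|})$. By (6), $\|(1-\mathbb P_{i+h})\eta_\mu\|_{L^2}\lesssim2^{-h}$. This function is supported in $\mu^*$. Telescoping gives
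$$|(g-Dz_{\mu^*},\eta_\mu)|\lesssim\sum_{h\ge0}2^{-h}\|(\mathbb P_{i+h+1}-\mathbb P_{i+h})g\|_{L^2(\mu^*)} .$$
Each cube equals $\mu^*$ for boundedly many $\mu$. By orthogonality, the squares of these quantities sum to $O(\|g\|_{L^2}^2)$.

It remains to bound $\sum|L_\mu(z_{\mu^*})|^2$, where $L_\mu(P)=(DP,\eta_\mu)$. By (7),
$$\sum_{\mu^*\subseteq Q}|L_\mu(P)|^2\lesssim\|DP\|_{L^2(Q)}^2 .$$
The required bound is a matrix Carleson embedding of the type proved by Culiuc and Treil [CT]. Lemma 5 gives a short proof.

Run the clocks on the points $z_Q$ down each branch, starting from the unit cubes. If clock $e$ rings at $Q$, it records $\delta^e_Q=z_Q-z_{Q'}$. Here $Q'$ is its previous ringing cube, and $z_{Q'}=0$ if there is none. Then
$$\sum_\mu|L_\mu(z_{\mu^*})|^2\lesssim\varepsilon^2\sum_\mu|L_\mu|^2+\sum_e\ \sum_{Q:\ e\text{ rings at }Q}\|D\delta_Q^e\|_{L^2(Q)}^2 .$$
By Pythagoras' theorem,
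$$\|D\delta^e_Q\|_{L^2(Q)}^2=\|g-Dz_{Q'}\|_{L^2(Q)}^2-\|g-Dz_Q\|_{L^2(Q)}^2 .$$
The ringing cubes with a given predecessor are disjoint. So for each $e$ the sum telescopes and is at most $\|g\|_{L^2}^2$. Let $\varepsilon\to0$. ∎

## 6. Proof of Theorem 3

We use the following form of the Fefferman–Phong inequality.

**Lemma 12.** *Let $\sigma>0$ and $q>p$. If $\|F\|_{L^q(B)}\lesssim r^{n/q-\sigma}$ for all balls $B$ of radius $r\le1$, then $\|Fw\|_{L^p}\lesssim\|w\|_{H^{\sigma,p}}$.*

*Proof.* We may take $w=\sum w_\mu\ell_\mu^\sigma\psi_\mu$ to be a finite sum of one colour. By the maximal theorem, $w^*=\sup|w_\mu|1_{\mu^*}$ satisfies $\|w^*\|_{L^p}\lesssim\|w\|_{H^{\sigma,p}}$. Let $\mathcal Q_i$ be the maximal cubes among the $\mu^*$ with $|w_\mu|>2^i$. Since $\sigma>0$,
$$|w|\lesssim\sum_i2^i\sum_{Q\in\mathcal Q_i}\ell(Q)^\sigma1_Q.$$
Hölder's inequality gives $\ell(Q)^\sigma\int_Q|Fg|\lesssim\int_Q(\mathcal M|g|^{q'})^{1/q'}$. Hence $\int|Fwg|\lesssim\int w^*(\mathcal M|g|^{q'})^{1/q'}$. This suffices because $q'<p'$. ∎

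Let $T$ be multiplication by $V$. If $m<0$, (W) forces $V=0$. If $m\ge0$ and $s=0$ or $t=0$, the theorem is the capacitary criterion from §1, its dual, or the trivial $L^p$ case. So assume $m\ge0$ and $s,t\ne0$.

By symmetry it suffices to discuss the conditions on $F$, and we may assume $s>0$. Put $\Gamma=\Lambda^{-t}V=F_0$.

*Necessity.* Property (W) makes $V$ tempered, and bounded if $m=0$. By Theorem 2, $D_F$ is bounded. If $u\in C_c^\infty$ equals $1$ near a compact set $E$, then $D_Fu=\Gamma$ on $E$. So $\int_E|\Gamma|^p\lesssim\|u\|_{H^{s,p}}^p$. The infimum of the right side over such $u$ is comparable to $\operatorname{Cap}_{s,p}(E)$ [AH, §3.3]. Hence $\Gamma\in X^{s,p}$.

*Sufficiency.* Testing $\Gamma\in X^{s,p}$ on cutoffs gives $\|\Gamma\|_{L^p(B)}\lesssim r^{n/p-s}$ for $r\le1$. Thus $\Gamma\in B^{-s}_{\infty,\infty}$ and $V\in B^{-m}_{\infty,\infty}$. This is (W) if $m>0$. If $m=0$, (W) is the hypothesis $V\in L^\infty$.

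Let $1\le|\alpha|\le s$. By (2), $F_\alpha$ is obtained from $\Gamma$ by a Fourier multiplier of order $-|\alpha|$. A Littlewood–Paley decomposition gives
$$F_\alpha=\sum_{j\ge0}2^{-j|\alpha|}\Gamma_j,\qquad\Gamma_j=2^{jn}\kappa_j(2^j\cdot)*\Gamma,$$
with $(\kappa_j)$ bounded in $\mathcal S$. The bound for $\Gamma$ on balls implies
$$\|\Gamma_j\|_\infty\lesssim2^{js},\qquad\|\nabla\Gamma_j\|_\infty\lesssim2^{j(s+1)},\qquad\|\Gamma_j\|_{L^p(B)}\lesssim r^{n/p-s}.$$
Take $q=p/(1-\frac1{2s})$. Interpolating the first and third bounds gives $\|\Gamma_j\|_{L^q(B)}\lesssim r^{n/q-s}(2^jr)^{1/2}$. So the terms with $2^jr>1$ have total $L^q(B)$ norm $O(r^{n/q+|\alpha|-s})$. The sum of the other terms is $O(r^{|\alpha|-s})$ if $|\alpha|<s$, and has gradient $O(1/r)$ if $|\alpha|=s$. For $r=1$ that sum is bounded.

Hence $F_\alpha\in\mathrm{bmo}$ when $|\alpha|=s$. When $0<|\alpha|<s$, Lemma 12 shows that $F_\alpha\partial^\alpha:H^{s,p}\to L^p$ is bounded. The term $F_0$ is bounded by hypothesis. Theorem 2 completes the proof. ∎

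## 7. Proof of Theorem 4

**(a)** We have $\rho_x\approx\rho_a$ when $|x-a|\le C\rho_a$. So there are points $a_i$, with $\rho_i=\rho_{a_i}$, such that the balls $B(a_i,\rho_i/2)$ cover $\mathbb R^n$ and every fixed dilate of the family has bounded overlap. Put
$$\|u\|_{\sigma,i}=\|(\rho_i^{-2}-\Delta)^{\sigma/2}u\|_{L^2}=\rho_i^{n/2-\sigma}\|u(a_i+\rho_i\cdot)\|_{H^\sigma}.$$
Let $\eta_i$ be supported in $B(a_i,C\rho_i)$, with $|\partial^\gamma\eta_i|\le C_\gamma\rho_i^{-|\gamma|}$. For every real $\sigma$,
$$\sum_i\|\eta_iu\|_{\sigma,i}^2\lesssim\|u\|_{W^\sigma}^2,\qquad\Big\|\sum_i\eta_iu_i\Big\|_{W^\sigma}^2\lesssim\sum_i\|u_i\|_{\sigma,i}^2 .\tag{8}$$
For integers $\sigma\ge0$, this follows from Leibniz's rule and the standard equivalence [BT]
$$\|u\|_{W^\sigma}\approx\sum_{|\gamma|\le\sigma}\|\langle x\rangle^{\sigma-|\gamma|}\partial^\gamma u\|_{L^2}.$$
The two maps in (8) are transposes of each other, which gives the negative integers. Interpolation gives all $\sigma$.

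Choose the $\eta_i$ supported in $B(a_i,\rho_i)$, with $\sum\eta_i^2=1$. Rescaling each term of $\langle V,uv\rangle=\sum\langle V,\eta_iu\cdot\eta_iv\rangle$ and using (8) gives
$$\|V\|_{W^s\to W^{-t}}\lesssim\sup_a\|V_a\|_{H^s\to H^{-t}}.$$
The second inequality in (8) also holds, by the same proof, for a single term with an arbitrary centre $a$. Apply it with the rescalings of $\chi$ and of a cutoff equal to $1$ on $\operatorname{supp}\chi$. This gives the reverse inequality. Now apply Theorem 3.

**(b)** Consider the rotated Bargmann transform
$$Uf(z)=(2/\pi)^{n/4}\int f(x)e^{2ix\cdot z-|x|^2+z^2/2}dx .$$
It maps the Hermite functions, dilated by $\sqrt2$ and normalized, to $i^{|\alpha|}z^\alpha/\sqrt{\alpha!}$. Dilations preserve each $W^\sigma$, so $U:W^\sigma\to F^{\sigma,2}$ is an isomorphism for all $\sigma$. Put $g_0=(2/\pi)^{n/4}e^{-|x|^2}$. Then $Ug_0=1$, and Fourier inversion shows that $U^{-1}\varphi=Vg_0$. Also
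$$U(2ix_jf)=(\partial_j-z_j)Uf.$$

Since $|\varphi(z)|\lesssim\langle z\rangle^Ne^{|z|^2/2}$ for some $N$, the integral defining $S_\varphi$ converges on polynomials, and $S_\varphi1=\varphi$. Its kernel $k=e^{z\cdot\bar w}\varphi(z-\bar w)$ satisfies
$$(\partial_{z_j}-z_j)k=(\bar w_j-\partial_{\bar w_j})k .$$
By Gaussian integration by parts, $S_\varphi$ commutes with each $\partial_j-z_j$ on polynomials. Therefore
$$U^{-1}S_\varphi U(Pg_0)=VPg_0\quad\text{for every polynomial }P .$$

The functions $Pg_0$ are dense in $\mathcal S$, as is $C_c^\infty$. Multiplication by $V$ is continuous from $\mathcal S$ to $\mathcal D'$. So the inequality $\|Vf\|_{W^{-t}}\le C\|f\|_{W^s}$ holds on one of these classes if and only if it holds on the other. Part (a) finishes the proof. ∎

## 8. A new phenomenon above order two

The condition $F_\alpha\in X^{s-|\alpha|,2}$ for all $|\alpha|<s$ is sufficient for $D_F$ to be bounded. For $s\le1$ it is also necessary. This fails already for form boundedness relative to $(1-\Delta)^2$.

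Let $n=3$, $s=t=2$, $x'=(x_2,x_3)$, and
$$b=|x'|^{-1}\big(\log\tfrac1{|x'|}\big)^{-3/4}1_{\{|x'|<1/2\}},\qquad T_iu=(1-\Delta)(b\,\partial_iu).$$
For $T_i$ we have $\Lambda^{-2}T_i=b\,\partial_i$. Since $b\in L^2(\mathbb R^2)$, the trace theorem for lines gives
$$\|b\,\partial_1u\|_{L^2}\le\|b\|_{L^2(\mathbb R^2)}\sup_{x'}\|\partial_1u(\cdot,x')\|_{L^2(\mathbb R)}\lesssim\|u\|_{H^2}.$$
So $T_1:H^2\to H^{-2}$ is bounded, and its operator $D_F$ is $b\,\partial_1$.

Now let $\eta\in C_c^\infty(\mathbb R^2)$ equal $1$ near $0$, and put $u_N=\chi(x)\,x_2\sum_{j=1}^N\eta(2^jx')$. The second derivatives of $x_2\eta(2^jx')$ are $O(2^j)$ and are supported where $|x'|\approx2^{-j}$. Hence $\|u_N\|_{H^2}^2\lesssim N$. But $\partial_2u_N=N$ for $|x_1|<\frac12$ and $|x'|<c2^{-N}$, so $\|b\,\partial_2u_N\|_{L^2}^2\gtrsim N^{3/2}$.

Thus $T_2$ is unbounded, and $b\notin X^{1,2}$. At higher order, boundedness depends on the direction of the coefficient vector $(F_\alpha)$ as well as on its length.
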